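# The null Penrose inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the null Penrose inequality in four spacetime dimensions. Suppose a null hypersurface satisfying the dominant energy condition extends smoothly from a weakly trapped sphere $S_0$ to null infinity. Then its Bondi energy is at least $\sqrt{|S_0|/16\pi}$. No symmetry, smallness or convexity is assumed. We also prove the sharp version with negative cosmological constant, a quasi-local version for the Liu–Yau mass, and the Gibbons–Penrose inequality in Schwarzschild spacetime conjectured by Brendle and Wang.

## 1. Introduction

Hu, Ma and Zhang [HMZ] prove that area is monotone along the null hypersurfaces ("caps") generated by convex-like submanifolds of Minkowski space. They ask what these objects mean physically and which classical inequalities they satisfy, and they point to the Penrose inequality. That inequality bounds the area of a section of a null hypersurface by the energy at infinity. We prove it in curved spacetimes.

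### 1.1 Statements

All data are smooth. Let $\mathcal N=I\times S^2$, with $I=[0,s_1]$ or $[0,\infty)$, be an immersed null hypersurface in a four-dimensional spacetime with Einstein tensor $G$. Its generator $L=\partial_s$ is affinely parametrized and may point to the future or to the past.

For $u:S^2\to I$, let $S_u$ be the section $\{s=u\}$. Let $\underline L$ be its null normal with $\langle L,\underline L\rangle=-2$. Write $\theta$ and $\underline\theta=\underline\theta[u]$ for the expansions along $L$ and $\underline L$, and $K$ for the Gauss curvature. The mean curvature vector satisfies $\langle\vec H,\vec H\rangle=-\theta\underline\theta$. A round sphere on a Minkowski light cone has $\theta=2/r$ and $\underline\theta=-2/r$.

We call a section *weakly trapped* if $\underline\theta\ge0$. When $\mathcal N$ runs to past null infinity, this says that the future outward expansion is nonpositive.

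Fix $\Lambda\le0$. We assume that on $\mathcal N$
$$G(L,L)\ge0,\qquad G(L,\underline L)\ge2\Lambda\quad\text{for every null }\underline L\text{ with }\langle L,\underline L\rangle=-2. \tag{E}$$
This follows from the dominant energy condition with cosmological constant $\Lambda$.

Put $P=-\theta\underline\theta+\frac43\Lambda$. The Hawking energy of a section is
$$m_H(S)=\sqrt{\frac{|S|}{16\pi}}\Big(1-\frac1{16\pi}\int_SP\Big).$$
For $I=[0,\infty)$, our asymptotic assumption is the following.

**(A)** As $s\to\infty$, uniformly on $S^2$, the area form of $S_s$ divided by $s^2$ has a positive limit, and
$$s\theta\to2,\qquad s^2K=1+o(s^{-1/2}),\qquad s^2P=4+o(s^{-1/2}).$$
Moreover, $E=\lim m_H(S_s)$ exists.

For $\Lambda=0$, (A) holds for an asymptotically flat null hypersurface in the sense of Mars and Soria whose limiting metric is the unit round metric. Then $E$ is the Bondi energy [MS, §2]. For $\Lambda<0$, we take (A) as the definition of the asymptotics and of the energy.

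**Theorem 1 (null Penrose inequality).** *Assume (E) and (A), and write $|S_0|=4\pi r_0^2$. Then*
$$E-\frac1{16\pi}\int_{S_0}\underline\theta\ \ge\ \frac{r_0}2\Big(1-\frac\Lambda3r_0^2\Big).$$
*In particular, if $\Lambda=0$ and $S_0$ is weakly trapped, then $E\ge\sqrt{|S_0|/16\pi}$.*

If (A) holds in every Bondi frame, as it does at a smooth null infinity, then minimizing over frames gives the last bound for the Bondi mass. Equality holds in Theorem 1 for the symmetry spheres of Schwarzschild and Schwarzschild–anti-de Sitter spacetime. We do not classify the equality cases.

**Theorem 2 (quasi-local version).** *Let $I=[0,s_1]$ and assume (E) with $\Lambda=0$. Suppose $S_0$ is weakly trapped, and that $K>0$ and $\theta>0>\underline\theta$ on $S_{s_1}$. Let $H_0$ be the mean curvature of the isometric embedding of $S_{s_1}$ in $\mathbb R^3$. Then the Liu–Yau mass [LY] satisfies*
$$\frac1{8\pi}\int_{S_{s_1}}\big(H_0-|\vec H|\big)\ \ge\ \sqrt{\frac{|S_0|}{16\pi}}.$$

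**Corollary 3 (the Brendle–Wang conjecture [BW]).** *Let $\Sigma$ be a spacelike sphere in the Schwarzschild exterior of mass $m>0$. Suppose its outward past null normal geodesics form a smooth null hypersurface extending to past null infinity. Normalize its generator by $\langle L,\partial_t\rangle=1$. Then*
$$-\int_\Sigma\underline\theta+16\pi m\ \ge\ \sqrt{16\pi|\Sigma|}.$$

### 1.2 Previous results

The conjecture goes back to Penrose [Pe]. Ludvigsen and Vickers [LV] claimed a proof, in which Bergqvist [Be] found a gap. The inequality was known in these cases:

- shear-free vacuum null hypersurfaces (Sauter [Sa]);
- vacuum perturbations of Schwarzschild (Alexakis [Al]);
- null hypersurfaces with a doubly convex foliation (Roesch [Ro]);
- null shells in Minkowski space, recently settled in all dimensions by Wan and Wang [WW].

Mars and Soria [MS] proved a general inequality in which $E$ is replaced by the limit of the Hawking energy along a foliation that need not become round. Brendle and Wang [BW] proved four special cases of Corollary 3. Alaee, Khuri and Yau [AKY] proved Penrose-like bounds for the Liu–Yau mass with constants depending on the data.

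For the ADM mass, the time-symmetric inequality is due to Huisken–Ilmanen [HI] and Bray [Br]. Bray, Dolmen, Khuri and Schmidt [BDKS] treat a special class of non-time-symmetric data, and report that OpenAI claimed the general case in October 2026. I have not examined the OpenAI manuscripts and cannot say what they imply at null infinity. Nothing below uses them.

### 1.3 Method

Bray and Khuri [BK] proposed coupling a warped Jang equation to inverse mean curvature flow. We solve a regularized null version of their system. Three facts make this possible.

1. On a null hypersurface the Jang metric can be written as $\varphi^2dt^2+\gamma(u)$. It contains no derivatives of the unknown $u$.
2. The Jang equation has a uniformly elliptic regularization in which $\varphi$ occurs only in a lower-order term.
3. Inverse mean curvature flow can be replaced by a uniformly elliptic equation. Its monotonicity formula has enough positivity to absorb both the regularization and a truncation of $\varphi$ to $[\delta,1]$.

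The monotone quantity is modelled on that of Agostiniani, Mantegazza, Mazzieri and Oronzio [AMMO]. Critical points are handled as in [AMO]. The reduction in §2 uses the null mean curvature flow of Roesch and Scheuer [RS].

## 2. Preliminaries and a reduction

The metric of $S_u$ is $\gamma(u(x),x)$, where $\gamma(s,\cdot)$ is the metric of $S_s$. Put $\chi=\frac12\partial_s\gamma$. Let $\mu(s,x)$ be the area density relative to a fixed round metric $\mathring g$. Then $\partial_s\mu=\theta\mu$, and Raychaudhuri's equation reads
$$\partial_s\theta=-|\chi|^2-G(L,L). \tag{2.1}$$

To treat all three results together, we allow a smooth function $B$ on $\mathcal N$ such that
$$G(L,L)\ge0,\qquad G(L,\underline L)+\partial_sB+\theta B\ge0\quad\text{for all }\underline L\text{ as in (E)}. \tag{2.2}$$
Set $\Theta[u]=\underline\theta[u]+B(u,\cdot)$. Theorem 2 is the case $B=0$ of the following.

**Theorem 4.** *Let $I=[0,s_1]$ and assume (2.2). Suppose $\Theta[0]\ge0$, and that $K>0$ and $\theta>0>\Theta$ on $S_{s_1}$. Then*
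$$\frac1{8\pi}\int_{S_{s_1}}\big(H_0-\sqrt{-\theta\Theta}\big)\ge\frac{r_0}2,\qquad\text{where } |S_0|=4\pi r_0^2.$$

By (2.1), $\theta>0$ everywhere, so $\mu$ increases with $s$. The statement is invariant under affine reparametrization of each generator, with $L\to cL$ and $B\to B/c$. So we take $s_1=1$.

### 2.1 Standard facts

The section $S_u$ has tangent vectors $\partial_i+u_iL$. Its second null normal is $\underline L+2\gamma^{ij}u_i\partial_j+|du|^2L$, where $\underline L$ is that of the sections $S_s$. Since $\nabla_LL=0$ and $\langle\nabla_iL,L\rangle=0$, we get
$$\Theta[u]=2\gamma^{ij}(u,x)\mathring\nabla_i\mathring\nabla_ju+Q(x,u,du), \tag{2.3}$$
where $Q$ is a polynomial of degree at most two in $du$. We extend $\gamma$ (as a metric), $\theta$ and the coefficients of $Q$ smoothly to $s\in\mathbb R$, constant in $s$ for large $|s|$.

For a family $u(t,\cdot)$ with $\dot u>0$, the null structure equations give
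$$\partial_t\underline\theta+\dot u\,\theta\underline\theta=\dot u\big(-2K+2\operatorname{div}\eta+2|\eta|^2+G(L,\underline L)\big).$$
Here $\eta$ is a connection form of the normal bundle of the section. See [MS, §2], with $k=\dot uL$. By (2.2),
$$\partial_t\Theta+\dot u\,\theta\Theta\ge2\dot u\big(-K+\operatorname{div}\eta+|\eta|^2\big). \tag{2.4}$$

Consider a foliation of a Riemannian 3-manifold with unit normal $\nu$, second fundamental form $A$, mean curvature $H$ and Gauss curvature $K$. The Gauss equation gives
$$R=2K+H^2-|A|^2+2\operatorname{div}(\nabla_\nu\nu-H\nu). \tag{2.5}$$

We use two theorems about mass.

**Shi–Tam** [ST, Theorem 2.1 and Lemma 4.2]. Let $S\subset\mathbb R^3$ be a closed surface with $K>0$. Let $\gamma^+_\tau$ be the metrics of its outer parallel surfaces, and let $H>0$ be a function on $S$. Then the exterior of $S$ carries a scalar-flat metric $g^+=N_+^2d\tau^2+\gamma_\tau^+$ with boundary mean curvature $H$. In Euclidean coordinates $y$, $g^+_{ij}=\delta_{ij}+O_2(|y|^{-1})$. The ADM mass is at most $\frac1{8\pi}\int_S(H_0-H)$.

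**Huisken–Ilmanen** [HI]. Consider an asymptotically flat manifold with $R\ge0$ that is diffeomorphic to the exterior of a ball. If its boundary $\Sigma$ is outward minimizing, then $\sqrt{|\Sigma|/16\pi}\,\big(1-\frac1{16\pi}\int_\Sigma H^2\big)$ is at most the ADM mass.

### 2.2 Reduction to an outermost section

**Lemma 5.** *In proving Theorem 4, we may assume that $\Theta[0]=0$ and that there is a smooth family of functions $W_\sigma$, $0\le\sigma\le1$, with*
$$W_0=0,\qquad W_1=1,\qquad\partial_\sigma W>0,\qquad\Theta[W_\sigma]\le-c_0\sigma\quad(c_0>0). \tag{2.6}$$

*Proof.* For small $b>0$, put $\Theta'[u]=\Theta[u]+bu/\mu(u)$. Then $\Theta'[0]\ge0>\Theta'[1]$. Solve
$$\partial_\tau f=\Theta'[f],\qquad f_0=1.$$
The maximum principle gives $0\le f\le1$ and $\partial_\tau f<0$. By (2.3), the equation is uniformly parabolic and can be written in divergence form with quadratic gradient growth. So $f$ exists for all time with uniform $C^k$ bounds [LSU, Ch. V]. It decreases smoothly to a function $u_*\ge0$ with $\Theta'[u_*]=0$.

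The positive function $e_\tau=f_\tau-u_*$ decreases in $\tau$. It solves a linear uniformly parabolic equation whose coefficients are bounded in $C^1$. The Schauder and Harnack estimates give, for $\tau\ge2$,
$$\|e_\tau\|_{C^2}\le C\max e_{\tau-1}\le C'\min e_\tau. \tag{2.7}$$

Set
$$\Theta''[u]=\Theta'[u]-\frac{b(u-u_*)}{\mu(u)}=\Theta[u]+\frac{bu_*}{\mu(u)}.$$
This replaces $B$ by $B+bu_*/\mu$, which leaves $\partial_sB+\theta B$ unchanged. For $0\le\alpha\le1$, Taylor's formula at $u_*$ gives
$$\Theta'[u_*+\alpha e_\tau]\le\alpha\,\Theta'[f_\tau]+C\alpha\|e_\tau\|_{C^2}^2.$$
By (2.7), there are $\tau_1$ and $c>0$ such that $\Theta''[u_*+\alpha e_\tau]\le-c\alpha e_\tau$ for $\tau\ge\tau_1$.

Choose a smooth nonincreasing function $\alpha(\tau)$ on $[0,\tau_1+1]$ that equals $1$ on $[0,\tau_1]$ and whose only zero is a simple zero at $\tau_1+1$. Put
$$W_\sigma=u_*+\alpha(\tau)e_\tau,\qquad\sigma=1-\frac{\tau}{\tau_1+1}.$$
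Reparametrize the generators so that $u_*$ becomes $0$ and $1$ stays fixed. Then (2.6) holds for $\Theta''$.

Finally, $|S_{u_*}|\ge|S_0|$, and $\theta\Theta''\to\theta\Theta$ on the outer section as $b\to0$. So the theorem for $\Theta''$ implies the theorem for $\Theta$. ∎

Assume (2.6) from now on. Let $g^+$ be the Shi–Tam extension of $S_1$ with $H=\sqrt{-\theta\Theta}$, and let $m$ be its mass. It suffices to prove
$$m\ge r_0/2. \tag{2.8}$$

## 3. The coupled system

There are two small parameters, $\delta\le\frac12$ and $d\le1$. Constants $C$ are independent of both. Constants $C_\delta$ are independent of $d$. Put $\varepsilon=\delta/4$ and $T=C_1/\delta$, where $C_1$ is fixed in Lemma 7.

**The profile.** Convolve $x\mapsto\max(\log\delta,\min(x,0))$ with a mollifier supported in $[-\delta,\delta]$, and call the result $\log\varphi(e^x)$. Then $\varphi$ is smooth on $[0,\infty)$. It equals $\delta$ for $V\le\delta/2$ and $1$ for $V\ge e^\delta$. Also
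$$\delta\le\varphi(V)\le1,\qquad\varphi(V)\le e^\delta\max(V,\delta),\qquad\beta:=V\varphi'/\varphi\in[0,1].$$
Define
$$k(V)=V\varphi(V)^{\delta-1},\qquad\kappa=Vk'/k=1-(1-\delta)\beta.$$
Then
$$\max(\delta,1-\beta)\le\kappa\le1,\qquad k(V)\ge e^{-\delta}\delta^\delta\min(1,V/\delta). \tag{3.1}$$

**The metric.** Let $M=[0,\infty)\times S^2$, with first coordinate $t$. Put
$$\mathcal C=[0,T]\times S^2,\qquad\mathcal D=[T,T+d]\times S^2.$$
Place the Shi–Tam metric on $\{t\ge T\}$ and write it as $g^+=N_+^2dt^2+\gamma_t^+$. Let $\zeta(t)\in[0,1]$ be a cutoff equal to $1$ for $t\le T+d/3$ and to $0$ for $t\ge T+2d/3$, with $|\zeta'|\le4/d$.

The unknowns are a function $u$ on $\mathcal C$ and a function $\rho$ on $M$. We extend $u$ past $t=T$ by Seeley's linear extension operator [Se], which is bounded on $C^k$, $C^{k,\alpha}$ and $W^{2,p}$. Define
$$g=N^2dt^2+\gamma_t,\qquad\gamma_t=\zeta\gamma(u)+(1-\zeta)\gamma_t^+,\qquad N=\varphi(V)^\zeta N_+^{1-\zeta},\qquad V=|d\rho|_g.$$
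The definition of $V$ is implicit: $V^2=\dot\rho^2/N^2+|d_x\rho|^2_{\gamma_t}$. It has exactly one solution, because the right side is nonincreasing in $V$. Since $\varphi$ is constant near $0$, $\varphi(V)$ is a smooth function of position, $u$ and $d\rho$.

**The equations** are
$$\varepsilon\ddot u+\Theta[u]+\theta\,\frac{\dot u^2}{\varphi(V)^2}=0\ \text{ on }\mathcal C,\qquad u|_{t=0}=0,\quad u|_{t=T}=1, \tag{3.2}$$
$$\operatorname{div}_g\big(\rho^{-2}\varphi(V)^{\delta-1}\nabla\rho\big)=0\ \text{ on }M,\qquad\rho|_{t=0}=r_0. \tag{3.3}$$

**Proposition 6.** *The system has a smooth solution with $\dot u>0$ on $\mathcal C$ and*
$$C_\delta^{-1}\le\frac{\rho}{1+t}\le C_\delta,\qquad\|u\|_{W^{2,4}(\mathcal C)}+\|V\|_{L^2(\mathcal D)}\le C_\delta.$$

*Proof.* **Step 1: ellipticity.** Identify $M$ with the exterior of a ball in $\mathbb R^3$, using the coordinates $y$ near infinity. For a covector $p$, let
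$$\mathbf a(u,p)=\varphi(V)^{\delta-1}\sqrt{\det g}\;g^{-1}p,$$
with $V$ and $g$ computed from $p$ in place of $d\rho$. Then (3.3) reads $\partial_i\big(\rho^{-2}\mathbf a^i(u,d\rho)\big)=0$.

Let $p\ne0$, and identify vectors and covectors using $g$. Put $n=N^{-1}\partial_t$, $\nu=p/V$, $c=\langle\nu,n\rangle$ and $\tilde\beta=\zeta\beta$. Varying $p$ in a direction $\xi$ changes $V$ at the rate $V'=\langle\nu,\xi\rangle/(1+\tilde\beta c^2)$. Hence $\partial_p\mathbf a(\xi,\xi)$ equals $\varphi^{\delta-1}\sqrt{\det g}$ times
$$|\xi|^2+V'\Big((\kappa-1+\tilde\beta)\langle\nu,\xi\rangle-2\tilde\beta c\langle n,\xi\rangle\Big)
=\frac{|\xi|^2-(1-\kappa)\langle\nu,\xi\rangle^2+\tilde\beta\,\big|c\xi-\langle\nu,\xi\rangle n\big|^2}{1+\tilde\beta c^2}.$$
This is at least $\frac\delta2|\xi|^2$.

Also $\mathbf a=\mathsf A(u,p)p$, where $\mathsf A$ is symmetric, bounded and uniformly positive. The matrix $\mathsf A$ is independent of $p$ for small $|p|$ and for large $|p|$. So $\mathbf a$ is Lipschitz and strongly monotone in $p$, with constants independent of $u$ and $d$.

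**Step 2: a compact map.** Put $\mathbf b(u,Z,p)=Z^2\mathbf a(u,p/Z^2)$. This extends continuously to $Z=0$ and has the same Lipschitz and monotonicity constants as $\mathbf a$. For $U=1/\rho$, equation (3.3) becomes $\partial_i\mathbf b^i(u,U,dU)=0$.

Let $v\in C^1(\mathcal C)$ have the boundary values in (3.2). Let $Z\in C_0(M)$, the space of continuous functions tending to $0$ at infinity. By the Browder–Minty theorem, there is a unique $U\in L^6$ with $dU\in L^2$ such that
$$\partial_i\mathbf b^i(v,Z,dU)=0,\qquad U|_{\partial M}=1/r_0.$$
It satisfies $\|dU\|_{L^2}\le C_\delta$.

This $U$ also solves a linear, symmetric, uniformly elliptic equation with bounded measurable coefficients. The Green's function of such an operator on $\mathbb R^3$ is comparable to $|y|^{-1}$ [LSW]. By comparison, $C_\delta^{-1}\le(1+t)U\le C_\delta$. With the De Giorgi–Nash estimate, this confines $U$ to a fixed compact subset of $C_0(M)$.

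Strong monotonicity and dominated convergence show that $dU\in L^2$ depends continuously on $(v,Z)$. So does $U\in C_0(M)$. Compute $\varphi\in[\delta,1]$ from $v$ and $d(1/U)$. It depends continuously on $(v,Z)$ in $L^p(\mathcal C)$ for every $p<\infty$.

For $\tau\in[0,1]$, let $u$ solve the linear problem
$$\varepsilon\ddot u+\big(2\tau\gamma^{ij}(v)+(1-\tau)\mathring g^{ij}\big)\mathring\nabla_i\mathring\nabla_ju=-\tau\Big(Q(x,v,d_xv)+\theta(v)\frac{\dot v^2}{\varphi^2}\Big) \tag{3.4}$$
with the boundary values in (3.2). By $W^{2,p}$ theory, $\mathcal F_\tau(v,Z)=(u,U)$ is a continuous compact homotopy. Fixed points of $\mathcal F_1$ solve the system.

**Step 3: fixed points with $\dot u\ge0$.** Such a fixed point of $\mathcal F_\tau$ has $0\le u\le1$. It solves a uniformly elliptic equation
$$a^{ij}(x,u)u_{ij}=O(1+|Du|^2),$$
with constants independent of $\tau$ and $d$. Writing this in divergence form gives a Hölder bound for $u$ up to the boundary [LU, Ch. 4, §1].

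It follows that $|Du|\le C_\delta$. Otherwise, dilate the domain about a maximum point of $|Du|$ so that the maximum becomes $1$. The dilated solutions are bounded in $C^{1,\alpha}$ on unit balls or half-balls, by $W^{2,p}$ estimates. Their oscillation there tends to zero, by the Hölder bound. This is a contradiction. Hence $u$ is bounded in every $W^{2,p}$, independently of $\tau$ and $d$.

Now $u\in C^{1,\alpha}$. By Step 1 and [Li, Theorem 1], $\rho=1/U$ is locally $C^{1,\alpha'}$ up to the boundary. Difference quotients and Schauder theory give $\rho\in C^{2,\alpha'}$. Alternating between the two equations shows that $u$ and $\rho$ are smooth.

Regard $\varphi$ as a given function in (3.4), with $v=u$. The constant $0$ is a solution and the constant $1$ is a supersolution. Hopf's lemma gives $\dot u>0$ at $t=0$ and at $t=T$. Differentiating in $t$ shows that $\dot u\ge0$ solves a homogeneous linear elliptic equation. The strong maximum principle gives $\dot u>0$ everywhere.

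**Step 4: degree.** Let
$$\mathcal O=\{(v,Z):\ \dot v>0,\ \|v\|_{C^1}<R_0,\ \|Z\|_\infty<R_0\},$$
with $R_0$ large. By Step 3, no $\mathcal F_\tau$ has a fixed point on $\partial\mathcal O$. For $\tau=0$ we have $u=t/T$. So $\mathcal F_0$ maps $\overline{\mathcal O}$ into the convex open set $\mathcal O$, and the Leray–Schauder degree is $1$. Therefore $\mathcal F_1$ has a fixed point in $\mathcal O$. ∎

**Lemma 7.** *For a suitable $C_1$, the solution satisfies $\dot u\le C\delta^2$ at $t=0$.*

*Proof.* Consider $\bar u=W_{\sigma(t)}$. Evaluate the left side of (3.2) on $\bar u$, with any value $\varphi\ge\delta$. By (2.6), the result is at most
$$\partial_\sigma W\cdot\big(\varepsilon\ddot\sigma-c_1\sigma+c_2\delta^{-2}\dot\sigma^2\big),$$
where $c_1,c_2>0$ are independent of $\delta$ and $d$. Put $c_3=c_1/(5c_2)$ and $l=\varepsilon\delta^2/(6c_2)$. Let $\sigma$ be the increasing solution of
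$$\dot\sigma^2=c_3\delta^2\big(\sigma+2le^{-\sigma/l}\big),\qquad\sigma(0)=0.$$
The bracket then equals $c_2c_3(3l-4le^{-\sigma/l}-4\sigma)\le-c_2c_3l<0$. So $\bar u$ and its time translates are strict supersolutions.

The function $\sigma$ reaches $1$ at a time $T_0<2/(\delta\sqrt{c_3})$. Take $C_1=2/\sqrt{c_3}$, so that $T_0<T$.

Define $\hat t(t,x)\in[0,T_0]$ by $u(t,x)=\bar u(\hat t,x)$. A positive maximum of $\hat t-t$ could occur only where $0<t<T$, and hence $0<u<1$. There a translate of $\bar u$ would touch $u$ from above, which is impossible. So $u\le\bar u$ for $t\le T_0$. Since both vanish at $t=0$, we get $\dot u(0,\cdot)\le C\dot\sigma(0)\le C\delta^2$. ∎

## 4. The scalar curvature

From now on, $\nabla$, $\operatorname{div}$ and $R$ refer to the smooth metric $g$. An index $t$ marks objects on the leaves $\{t\}\times S^2$, whose unit normal is $n$. For a field $Y$ tangent to the leaves, $\operatorname{div}Y=\operatorname{div}_tY+Y(\log N)$. By (2.5),
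$$R=2K_t+H_t^2-|A_t|^2-2\operatorname{div}\big(H_tn+\nabla^t\log N\big). \tag{4.1}$$
Where $V>0$, put $w=\nabla\log V$.

**Proposition 8.** *For each $\delta$ and all sufficiently small $d$, there are a vector field $q$ and a bounded function $\mathcal E\ge0$ with the following properties. The field $q$ is smooth on each of $\mathcal C$ and $\mathcal D$, and vanishes beyond $\mathcal D$.*

1. *Where $V>0$, we have $VR\ge2\operatorname{div}(Vq)-\kappa V|w|^2-\mathcal E$. Moreover $\int_M\mathcal E\le\delta$.*
2. *At $t=T$ and at $t=T+d$, the limit of $\langle q,n\rangle$ from below is at least its limit from above.*
3. *At $t=0$, $|H_t+\langle q,n\rangle|\le C\delta$.*

*Proof.* **On $\mathcal C$.** Here $N=\varphi$. Put $z=\dot u/\varphi>0$, so that $A_t=z\chi$ and $H_t=z\theta$. From (2.4) and (2.1) we get
$$\operatorname{div}\Big(\frac\Theta zn\Big)\ge-2K_t+2\operatorname{div}_t\eta+2|\eta|^2-\frac\Theta z\,n(\log z),$$
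$$\operatorname{div}(H_tn)\le H_t^2-|A_t|^2+H_t\,n(\log z).$$
Insert these in (4.1), and write $J=\Theta/z+z\theta$. This gives
$$R\ge-\operatorname{div}(Jn)-J\,n(\log z)+2\operatorname{div}_t\eta+2|\eta|^2-\frac{2\Delta_t\varphi}{\varphi}.$$
Set $Y=\eta-\nabla^t\log\varphi$ and $q=Y-\frac12Jn$. The inequality becomes
$$R\ge2\operatorname{div}q+2q(\log\varphi)+2|Y|^2+J\,n\Big(\log\frac{\varphi^2}{\dot u}\Big).$$

Equation (3.2) says that $\varepsilon\ddot u=-zJ$. Hence $n(\log\dot u)=-J/(\varepsilon\varphi^2)$, and the last term equals
$$\frac{J^2}{\varepsilon\varphi^2}+2J\,n(\log\varphi)\ \ge\ \frac12J^2-2\varepsilon|\nabla\log\varphi|^2.$$
Since $\nabla\log\varphi=\beta w$, we obtain
$$\begin{aligned}
VR-2\operatorname{div}(Vq)&\ge V\big(2|q|^2-2(1-\beta)\langle q,w\rangle-2\varepsilon|w|^2\big)\\
&\ge-V\Big(\frac{(1-\beta)^2}2+\frac\delta2\Big)|w|^2\ \ge\ -\kappa V|w|^2,
\end{aligned}$$
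by (3.1). So (1) holds on $\mathcal C$ with $\mathcal E=0$.

We also have
$$H_t+\langle q,n\rangle=\tfrac12\big(z\theta-\Theta/z\big). \tag{4.2}$$
At $t=0$ we have $\Theta=0$, and $z\le C\delta$ by Lemma 7. This proves (3).

**On $\mathcal D$.** Let $H_t^+$ be the mean curvature of the leaves in $g^+$. Set
$$q=(H_t^+-H_t)n-\nabla^t\log N.$$
At $t=T$, the right side of (4.2) is at least $\sqrt{-\theta\Theta}=H_T^+$. At $t=T+d$ we have $\langle q,n\rangle=0$. This proves (2).

Since $\gamma(u)=\gamma^+_t$ at $t=T$ and $\|u\|_{C^1}\le C_\delta$, we have $|\partial_t\gamma_t|\le C_\delta$. So (4.1) gives
$$R\ge2\operatorname{div}q-C_\delta(1+|K_t|).$$
Next, $\nabla^t\log N=\zeta\beta\,\nabla^t\log V+O(1)$, so $-\langle q,w\rangle\ge-C_\delta|w|$. As $\kappa\ge\delta$, the inequality in (1) holds with $\mathcal E=C_\delta V(1+|K_t|)$.

The cutoff $\zeta$ depends only on $t$, so Proposition 6 gives $\|K_t\|_{L^4(\mathcal D)}\le C_\delta$. By Hölder's inequality, $\int_{\mathcal D}\mathcal E\le C_\delta d^{1/4}$. This is at most $\delta$ for small $d$.

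**Beyond $\mathcal D$,** we have $R=0$ and take $\mathcal E=0$. ∎

Fix such a $d$. Take it small enough that the area density $\mu_t$ of $\gamma_t$ satisfies
$$\mu_t\ge\mu_0\quad\text{on }M. \tag{4.3}$$
This holds on $\mathcal C$ because $\theta>0$, and beyond $\mathcal D$ by convexity. On $\mathcal D$, $\mu_t$ is within $C_\delta d$ of $\mu(1,\cdot)>\mu_0$.

## 5. Monotonicity

Let $\Sigma_r=\{\rho=r\}$. The function $1/\rho$ solves a linear elliptic equation without zero-order term. Hence $\rho>r_0$ in the interior, and $V>0$ on $\partial M$.

Every regular level set is connected. Indeed, by the maximum principle each component must enclose $\partial M$. Two such components would bound a compact region on which $\rho$ is constant. Therefore
$$\int_{\Sigma_r}K_\Sigma\le4\pi, \tag{5.1}$$
where $K_\Sigma$ is the Gauss curvature of the level set.

Where $V>0$, let $\nu=\nabla\rho/V$. Let $H$ and $\mathring A$ be the mean curvature and the trace-free second fundamental form of the level sets. Write $w=w^\top+w_\nu\nu$. Then $\nabla_\nu\nu=w^\top$. Equation (3.3) is $\operatorname{div}(\rho^{-2}k(V)\nu)=0$, that is,
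$$H-\frac{2V}\rho=-\kappa w_\nu. \tag{5.2}$$

Define
$$X=2V(w^\top-H\nu)+\frac{2V^2}\rho\nu.$$
By (2.5), (5.2) and $\kappa\le1$,
$$\begin{aligned}
\frac{\operatorname{div}X}V&=R-2K_\Sigma+|\mathring A|^2+2|w^\top|^2-\frac12\Big(H-\frac{2V}\rho\Big)^2-2w_\nu\Big(H-\frac{2V}\rho\Big)\\
&\ge R-2K_\Sigma+\tfrac32\kappa|w|^2.
\end{aligned} \tag{5.3}$$

Put $\mathbf Z=X-2Vq$. For regular values $r$, define
$$F(r)=8\pi r+\int_{\Sigma_r}\langle\mathbf Z,\nu\rangle=8\pi r+\int_{\Sigma_r}\Big(\frac{2V^2}r-2V\big(H+\langle q,\nu\rangle\big)\Big).$$

**Proposition 9.** *For every regular value $r>\max_{\mathcal C\cup\mathcal D}\rho$, we have $F(r)\ge8\pi r_0-C\delta$.*

*Proof.* By (5.3) and Proposition 8(1),
$$\operatorname{div}\mathbf Z\ge-2VK_\Sigma-\mathcal E\quad\text{where }V>0. \tag{5.4}$$

We justify integration across the critical set in $\Omega=\{\rho\le r\}$. In this argument, $C'$ may depend on the solution and on $r$. Where $0<V<\delta/2$ we have $\kappa=1$, so (5.2) gives
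$$\mathbf Z=2\nabla V-2V\big(\nabla\log\rho+q\big).$$
The function $V$ is Lipschitz. The Bochner formula and Kato's inequality give $\Delta V\ge-C'$ where $V>0$. So $\operatorname{div}\mathbf Z$ is bounded below on $\Omega\cap\{V>0\}$.

Let $\psi$ be smooth and nondecreasing, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Put $\psi_j=\psi(2^jV)$. For large $j$,
$$\langle\nabla\psi_j,\mathbf Z\rangle\ge-C'\,\mathbf 1_{\{0<V\le2^{1-j}\}},$$
and the integral of the right side tends to zero.

Apply the divergence theorem to $\psi_j\mathbf Z$ on each of the three pieces of $\Omega$. The interface terms are nonpositive by Proposition 8(2). Monotone convergence shows that $\operatorname{div}\mathbf Z$ is integrable on $\Omega\cap\{V>0\}$, and that
$$\int_{\Omega\cap\{V>0\}}\operatorname{div}\mathbf Z\le\int_{\Sigma_r}\langle\mathbf Z,\nu\rangle-\int_{\partial M}\langle\mathbf Z,\nu\rangle.$$
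By the coarea formula, Sard's theorem, (5.4) and (5.1), the left side is at least $-8\pi(r-r_0)-\delta$. Thus $F(r)\ge F(r_0)-\delta$.

Finally, completing the square and using Proposition 8(3),
$$F(r_0)\ge8\pi r_0-\frac{r_0}2\int_{\partial M}\big(H+\langle q,\nu\rangle\big)^2\ge8\pi r_0-C\delta^2.\qquad∎$$

## 6. The flux and the limit at infinity

By (3.3), the flux $\Phi=r^{-2}\int_{\Sigma_r}k(V)$ is the same for all regular values $r$. The monotonicity of area along the generators bounds it from below.

**Lemma 10.** $\liminf_{\delta\to0}\Phi\ge4\pi$.

*Proof.* Let $a=\mu_0/\mu_t$, so that $a\le1$ by (4.3). By (3.1),
$$e^\delta\delta^{-\delta}\,k(V)V\ge\min\Big(V,\frac{V^2}\delta\Big)\ge aV-\delta a^2\,\mathbf 1_{\{V<\delta\}}.$$
The volume form of $g$ is $a^{-1}N\,dt\,dA_0$, where $dA_0$ is the area form of $S_0$. Integrate over $\{\rho<r_0+\sqrt\delta\}$, one $t$-line at a time.

Since $NV\ge|\dot\rho|$, the first term contributes at least $\sqrt\delta$ on each line.

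The second term subtracts at most $\delta\int_{\{V<\delta\}}aN\,dt$. On $\mathcal C\cap\{V<\delta\}$ we have $N\le2\delta$. For $t\ge T$ we have $aN\le C(1+t-T)^{-2}$. So this term is at most $2\delta^2T+C\delta\le C\delta$.

The coarea formula now gives
$$\Phi\,(r_0+\sqrt\delta)^2\sqrt\delta\ \ge\int_{\{\rho<r_0+\sqrt\delta\}}k(V)V\ \ge\ e^{-\delta}\delta^\delta\,4\pi r_0^2\,(\sqrt\delta-C\delta).\qquad∎$$

**Lemma 11.** *There is $\lambda>0$ with $\Phi=4\pi k(\lambda)/\lambda^2$ such that $\ell^{-1}\rho(\ell y)\to\lambda|y|$ in $C^2_{\rm loc}(\mathbb R^3\setminus0)$ as $\ell\to\infty$. Moreover,*
$$\limsup_{r\to\infty}F(r)\le16\pi m\lambda.$$

*Proof.* The functions $\ell^{-1}\rho(\ell y)$ are comparable to $|y|$. They solve (3.3) for rescaled metrics that converge to the Euclidean metric in $C^2_{\rm loc}$. Interior estimates bound them in $C^{2,\alpha}_{\rm loc}$.

Let $\lambda=\limsup_{|y|\to\infty}\rho/|y|$. Along a suitable sequence of scales, the limit is a Euclidean solution $\rho_\infty\le\lambda|y|$, with equality at some point. The function $\lambda|y|$ is also a solution. By the strong maximum principle, $\rho_\infty=\lambda|y|$. Computing the flux gives $\Phi=4\pi k(\lambda)/\lambda^2$.

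The same argument applies to the lower limit of $\rho/|y|$. Since $k(\lambda)/\lambda^2$ is strictly decreasing, the two limits agree. This proves the first claim.

So for large $r$, the sets $\Sigma_r$ are mean-convex spheres that foliate the end. In particular they are outward minimizing. Also $|\Sigma_r|=(1+o(1))\,4\pi r^2/\lambda^2$ and $F(r)=O(r)$. For such $r$, (5.3) and (5.2) give
$$F'(r)\ge\frac32\int_{\Sigma_r}\kappa w_\nu^2\ge\frac32\int_{\Sigma_r}\Big(H-\frac{2V}r\Big)^2.$$
Combining this with the Huisken–Ilmanen theorem,
$$F(r)=8\pi r\Big(1-\frac1{16\pi}\int_{\Sigma_r}H^2\Big)+\frac r2\int_{\Sigma_r}\Big(H-\frac{2V}r\Big)^2\le16\pi m\lambda+o(1)+\frac r3F'(r).$$
Take any $F_*>16\pi m\lambda$. Then $r^{-3}(F-F_*)$ is eventually nondecreasing, and it tends to $0$. Hence $F\le F_*$ for large $r$. ∎

**Proof of Theorem 4.** Proposition 9 and Lemma 11 give
$$16\pi m\lambda\ge8\pi r_0-C\delta.$$
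In particular $m>0$. If $\lambda\ge e^\delta$, then $k(\lambda)=\lambda$ and so $\lambda=4\pi/\Phi$. Thus $\lambda\le\max(e^\delta,4\pi/\Phi)$, and Lemma 10 gives $\limsup_{\delta\to0}\lambda\le1$. Letting $\delta\to0$ proves (2.8). ∎

## 7. Proof of Theorem 1

By (A) and (2.1), $\theta>0$ on $\mathcal N$. Let $a=\mu(0,\cdot)/\mu(s,\cdot)\le1$, and define
$$B=-a\,\underline\theta[0]-\frac{4\Lambda}{3\theta}\big(1-a^{3/2}\big).$$
Then $\Theta[0]=0$. Since $\partial_sa=-\theta a$ and $\partial_s(1/\theta)\ge\frac12$,
$$\partial_sB+\theta B\ge-\frac{4\Lambda}3\Big(1+\frac12a^{3/2}+\frac12\big(1-a^{3/2}\big)\Big)=-2\Lambda.$$
So (E) implies (2.2).

Let $r$ be the area radius of $S_s$. By (A) and Gauss–Bonnet, $r=s(1+o(s^{-1/2}))$. Since $a=O(s^{-2})$, on $S_s$ we have
$$-\theta\Theta=P+\theta a\,\underline\theta[0]-\tfrac43\Lambda a^{3/2}=\frac4{r^2}\big(1+o(r^{-1/2})\big). \tag{7.1}$$
Hence Theorem 4 applies on $[0,s]$ for all large $s$. Expanding the square root in (7.1) gives
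$$\frac1{8\pi}\int_{S_s}\sqrt{-\theta\Theta}=r-\frac r2\Big(1+\frac1{16\pi}\int_{S_s}\theta\Theta\Big)+o(1). \tag{7.2}$$

We claim that
$$\frac1{8\pi}\int_{S_s}H_0=r+o(1). \tag{7.3}$$
Scale the Euclidean image of $S_s$ to have area $4\pi$, and parametrize it by its Gauss map. Then $1/K=1+\xi$, where $\xi=o(r^{-1/2})$ has mean zero. After a translation, the support function is $\bar h+h_1$. Here $\bar h$ is constant, and $h_1$ is orthogonal to the spherical harmonics of degree at most one. The total mean curvature is $8\pi\bar h$.

The formula for the area gives
$$4\pi=4\pi\bar h^2+\int\Big(h_1^2-\frac12|\nabla h_1|^2\Big)\le4\pi\bar h^2-2\|h_1\|_2^2.$$
In particular $\bar h\ge1$. The isoperimetric inequality gives
$$4\pi\ge3\,\mathrm{Vol}=4\pi\bar h+\int h_1\xi.$$
Together these yield $16\pi^2(\bar h-1)^2\le2\pi(\bar h^2-1)\|\xi\|_2^2$. So $\bar h=1+o(1/r)$, which is (7.3).

Theorem 4 and (7.1)–(7.3) now give
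$$\frac{r_0}2\le m_H(S_s)-\frac r{32\pi}\int_{S_s}\theta a\,\underline\theta[0]+\frac{\Lambda r}{24\pi}\int_{S_s}a^{3/2}+o(1).$$
The second term on the right tends to $-\frac1{16\pi}\int_{S_0}\underline\theta$. By Hölder's inequality,
$$\int_{S_s}a^{3/2}\ge|S_0|^{3/2}|S_s|^{-1/2}=\frac{4\pi r_0^3}r.$$
Since $\Lambda\le0$, the third term is at most $\Lambda r_0^3/6$. Let $s\to\infty$. ∎

## 8. Proof of Corollary 3

In this section $t$, $r$ and $\omega\in S^2$ are Schwarzschild coordinates. Reverse time, so that $L$ is future-directed and $\langle L,\partial_t\rangle=-1$. We show that, after an arbitrarily small perturbation of $\Sigma$, (A) holds with $E=m$. Theorem 1 and continuity then give the corollary.

**The generators near infinity.** Let $\mathbf J(y)\in\mathbb R^3$ be the angular momentum of the generator through $y\in\Sigma$. Along this generator,
$$\frac{d\omega}{ds}=\frac{\mathbf J\times\omega}{r^2},\qquad\Big(\frac{dr}{ds}\Big)^2=1-\frac{|\mathbf J|^2}{r^2}\Big(1-\frac{2m}r\Big).$$
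Let $\mathcal R(v)$ denote rotation about $v$ through the angle $|v|$. For small $x>0$, each generator meets $\{r=1/x\}$ exactly once, at the angular position
$$\omega_x=\mathcal R(-\tau\mathbf J)\,\omega_0,\qquad\tau=\int_0^x\frac{d\xi}{\sqrt{1-|\mathbf J|^2\xi^2(1-2m\xi)}}=x+O(x^3).$$
Here $\omega_0:\Sigma\to S^2$ is smooth, and the error bound holds in $C^1(\Sigma)$.

The generators are complete and have no focal points, so $\theta\ge0$ by (2.1). The section $\{r=1/x\}$ therefore has area form at least that of $\Sigma$. Its metric is at most $x^{-2}\omega_x^*\mathring g$. Hence
$$|\det d\omega_x|\ge cx^2\quad\text{for some }c>0. \tag{8.1}$$

**Making $\omega_0$ a diffeomorphism.** For small $\epsilon>0$, move the generator through $y$ by the rotation $\mathcal R(-\epsilon\mathbf J(y))$, and translate it in time by $-\frac\epsilon2|\mathbf J(y)|^2$.

The variation vectors of the new family are still orthogonal to $L$. Indeed, the rotation adds $-\epsilon\,\mathbf J\cdot d\mathbf J$ to their product with $L$, and the translation adds the opposite. The normalization of $L$ is unchanged.

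The new angular maps are
$$\omega_x^\epsilon=\mathcal R\big(-(\tau+\epsilon)\mathbf J\big)\,\omega_0=\omega_{x+\epsilon}+O\big((x+\epsilon)^3\big)\quad\text{in }C^1.$$
By (8.1), they are local diffeomorphisms for $0\le x\le x_1$ and small $\epsilon>0$, where $x_1>0$ is independent of $\epsilon$. On the remaining compact part of $\mathcal N$, the immersion property persists for small $\epsilon$.

So the new family is a smooth null hypersurface, and its initial section converges smoothly to $\Sigma$ as $\epsilon\to0$. We may therefore assume that $\omega_0$ is a local diffeomorphism, and hence a diffeomorphism.

**Verification of (A).** Let $r_*$ be the tortoise coordinate. By the geodesic equations, $r-s$, $t-r_*$ and $\omega$ are smooth functions of $(1/s,y)$ up to $1/s=0$. The restrictions of $dr$ and $dt$ to $S_s$ are thus bounded in every $C^k(\Sigma)$. So $s^{-2}\gamma$ is smooth in $1/s$, with limit $\omega_0^*\mathring g$. In $\gamma$-norms,
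$$s^2K=1+O(s^{-1}),\qquad\chi=s^{-1}\gamma+O(s^{-2}).$$

Along $S_s$, write $\partial_t=\frac12\underline L+\frac12fL+Y$ with $Y$ tangential. Then $Y^\flat=-(1-2m/r)\,dt|_{S_s}$ and $f=1-2m/r+|Y|^2$. The Killing equation gives the second fundamental form along $\underline L$:
$$\underline\chi=-f\chi-\mathcal L_Y\gamma=-s^{-1}\gamma+O(s^{-2}).$$
This proves the decay conditions in (A).

In a static orthonormal frame, the tangent planes of $S_s$ approach those of the symmetry spheres. The ambient sectional curvature of the latter planes is $2m/r^3$. The trace-free parts of $\chi$ and $\underline\chi$ are $O(s^{-2})$. So the Gauss equation gives
$$K+\tfrac14\theta\underline\theta=2ms^{-3}+o(s^{-3}).$$
By Gauss–Bonnet, $m_H(S_s)\to m$. ∎
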